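\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Glob}{Glob}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\PR}{PR}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\bbA}{\mathbb A}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbG}{\mathbb G}
\newcommand{\bbP}{\mathbb P}
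\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbS}{\mathbb S}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fra}{\mathfrak a}

\title{On the distribution of Selmer groups of elliptic curves over $\bbF_q(X)$ with two marked points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
Thorne showed that the 2-Selmer groups of elliptic curves over $\bbF_q(X)$ with two marked points and square-free discriminant have average size 12. For every prime $\ell$ and every $k\geq1$, we compute the $k$-th moment of the size of the $\ell$-Selmer group in this family. Here $q$ is fixed, prime to $6\ell$, and large in terms of $\ell$, $k$ and the genus of $X$. We also show that the root number is equidistributed, and deduce the Poonen--Rains distribution up to an error which tends to zero with $1/q$. The method applies to every weighted homogeneous family of elliptic curves with square-free discriminant.
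\end{abstract}
\tableofcontents

\section{Introduction}

Let $K$ be a global field and $\ell$ a prime different from its characteristic. The $\ell$-Selmer group of an elliptic curve $E/K$ is a finite $\bbF_\ell$-vector space $\Sel_\ell(E)$ containing $E(K)/\ell E(K)$. Poonen and Rains \cite{PR12} conjecture that, as $E$ varies, it has dimension $s$ with probability
\[ \PR_\ell(s)=\prod_{i\geq0}(1+\ell^{-i})^{-1}\prod_{i=1}^s\frac{\ell}{\ell^i-1}. \]
The $k$-th moment of $\ell^s$ for this distribution is $\prod_{i=1}^k(\ell^i+1)$. In a family with marked points, one expects the same behaviour from the quotient of $\Sel_\ell(E)$ by the classes of those points.

We study this expectation when $K=\bbF_q(X)$, where $X$ is a smooth, projective, geometrically connected curve of genus $g$. For a line bundle $L$ on $X$, let $\cX_L$ be the set of isomorphism classes of triples $(E,P,Q)$ such that:
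\begin{enumerate}
\item $E/K$ is an elliptic curve whose minimal regular model has Hodge bundle $L$, and only fibres of types $I_0$ and $I_1$.
\item $P,Q\in E(K)$, and the sections of this model defined by $P$, $Q$ and the origin are pairwise disjoint.
\end{enumerate}
Thorne \cite[Theorem 1.1]{Tho16} proved that in characteristic greater than $19$ the average of $|\Sel_2(E)|$ over $\cX_{L^{\otimes2}}$ tends to $12$ as $\deg L\to\infty$. Our first theorem gives every moment, at every prime. Write $\varepsilon(E)$ for the root number of $E$.

\begin{theorem}\label{thm_moments}
Given $\ell$, $k\geq1$ and $g$, there are constants $q_0,c>0$ with the following property. If $q\geq q_0$ is prime to $6\ell$ and $X/\bbF_q$ has genus $g$, then as $\deg L\to\infty$,
\begin{align*}
\frac1{|\cX_L|}\sum_{(E,P,Q)\in\cX_L}|\Sel_\ell(E)|^k&=\ell^{2k}\prod_{i=1}^k(\ell^i+1)+O(q^{-c\deg L}),\\
\frac1{|\cX_L|}\sum_{(E,P,Q)\in\cX_L}\varepsilon(E)&=O(q^{-c\deg L}).
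\end{align*}
\end{theorem}

For example, the first three moments of $|\Sel_2(E)|$ are $12$, $240$ and $8640$, and the average of $|\Sel_3(E)|$ is $36$.

\begin{corollary}\label{cor_distribution}
Fix $g$ and $\delta>0$.
\begin{enumerate}
\item If $q$ is prime to $6\ell$ and large enough in terms of $g,\ell,\delta$, then
\[ \limsup_{\deg L\to\infty}\ \sum_{s\geq0}\left|\frac{|\{(E,P,Q)\in\cX_L:\dim\Sel_\ell(E)=s+2\}|}{|\cX_L|}-\PR_\ell(s)\right|\leq\delta. \]
\item Let $q$ be prime to $6$ and large enough in terms of $g,\delta$. For all $L$ of large degree, a proportion at least $1/2-\delta$ of the curves in $\cX_L$ have rank exactly $2$, and a proportion at least $1-\delta$ have rank $2$ or $3$.
\end{enumerate}
\end{corollary}

\begin{remark}
\begin{enumerate}
\item The field $\bbF_q$ is fixed while the height grows. However, $q_0$ depends on $k$, so we do not prove the exact Poonen--Rains distribution over any single field. We say nothing about small $q$, where Thorne's theorem still applies, or about his equidistribution theorem for torsors. We keep his square-free condition, but $L$ need not be a square and the characteristic may be as small as $5$.
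\item Over $\bbQ$, Bhargava and Ho \cite{BH22} proved the upper bound $12$ for the average of $|\Sel_2|$ with two marked points. Without marked points, orbit counting gives the averages of $|\Sel_n|$ for $n\leq5$ \cite{BSW26}, and an upper bound for the second moment of $|\Sel_2|$ over $\bbQ$ \cite{BSS21}. For the unmarked family, \cite{Lan21,FLR23} treat the limit in which $q\to\infty$ first.
\item The closest results for fixed large $q$ are those of Ellenberg--Landesman \cite{EL23} and Landesman--Levy \cite{LL25} on quadratic twist families, and those of Ellenberg--Shusterman \cite{ES26} on M\"obius sums over conductors. They rest on the topology of Hurwitz spaces, whose branch points move freely. The singular fibres in our families do not move freely, and we do not use these results.
\end{enumerate}
\end{remark}

Theorem \ref{thm_moments} is a case of a theorem about general families. Let $B=\bbA^n_{\bbF_q}$, with coordinates of positive weights $w_1,\dots,w_n$. Let $c_4,c_6\in\bbF_q[B]$ be homogeneous of weights $4h,6h$, where $h\geq1$, and suppose that $\Delta=4c_4^3+27c_6^2$ is non-zero and square-free. Let $E$ be the curve $y^2=x^3+c_4x+c_6$. We write $T$ for the group of classes in $H^1(\overline\bbF_q(B),E[\ell])$ which are trivial on the inertia group of every prime divisor of $B$. It is finite, and plays the part of the marked points. Let $U_L\subset\bigoplus_iH^0(X,L^{w_i})$ be the open set of $b$ for which $\Delta(b)$ has only simple zeros. Each $b\in U_L(\bbF_q)$ defines an elliptic curve $E_b/K$.

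\begin{theorem}\label{thm_general}
There are $q_0,c>0$, depending only on $\ell,k,g,h$ and the weights, such that if $q\geq q_0$ is prime to $6\ell$, then as $\deg L\to\infty$,
\[ \frac1{|U_L(\bbF_q)|}\sum_{b\in U_L(\bbF_q)}|\Sel_\ell(E_b)|^k=|T^{\Fr}|^k\prod_{i=1}^k(\ell^i+1)+O(q^{-c\deg L}). \]
Moreover, the average of $\varepsilon(E_b)$ is $O(q^{-c\deg L})$.
\end{theorem}

As in \cite{deJ02,Lan21}, we realize the Selmer groups as Frobenius invariants in a local system $V$. Following the strategy of \cite{EVW16}, it then suffices to show that the non-constant part of the sheaf of functions on $V^k$ has no cohomology in degrees up to a multiple of $\deg L$.

We prove this in three steps. First, a Lefschetz argument shows that a class of low degree is detected on equations which are non-minimal at many fixed points of $X$. (For earlier uses of perversity to obtain cancellation at fixed $q$, see \cite{SS22}.) Second, we replace the non-minimal points by rational tails attached to $X$, in the spirit of Segal's gluing of rational functions \cite{Seg79}. The Weil representation \cite{Wei64} reduces us to Selmer classes which vanish on the tails. Third, we let the tails move along $X$. If the Selmer class is non-trivial, then many tails carry a local system without invariants, and the cohomology is pushed into high degree. The diagrams which join these steps are modelled on those of embedding calculus \cite{Wei99}. The factor $\prod(\ell^i+1)$ appears as the number of Lagrangian subspaces of $\bbF_\ell^{2k}$.

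In \S\ref{sec_families} we introduce $V$ and compute $T$ for two marked points. In \S\ref{sec_degenerations} we describe how $V$ degenerates, and in \S\ref{sec_weil} we analyse its local invariants. The vanishing theorem is proved in \S\ref{sec_vanishing}, and the results above are deduced in \S\ref{sec_counting}.

\subsection{Notation}
The characteristic $p$ never divides $6\ell$. In \S\S\ref{sec_families}--\ref{sec_vanishing} we work over an algebraically closed field $\kappa\supset\bbF_q$ unless Frobenius is mentioned, and usually omit Tate twists. We put $\Lambda=\overline\bbQ_2$ and identify it with $\mathbb C$. The lisse $\Lambda$-sheaves that we use have finite monodromy, so they are semisimple. A complex has \emph{degree $\geq a$} if its cohomology vanishes in degrees less than $a$. We write $\fib$ for the mapping fibre. A subspace is \emph{isotropic} if the bilinear form vanishes identically on it. For a finite set $Z$, $\Fun_0(Z)$ is the space of $\Lambda$-valued functions on $Z$ with sum zero. Implied constants may depend on everything except $L$.

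\section{Families of elliptic curves}\label{sec_families}

Fix a family as in Theorem \ref{thm_general}. Let $\cM$ be the $\ell$-torsion in the smooth locus of the Weierstrass curve. It is an \'etale sheaf on $[B/\bbG_m]$. If $C$ is a projective nodal curve with a line bundle $L$, a \emph{section} is an element $b\in\bigoplus_iH^0(C,L^{w_i})$. It defines a map $C\to[B/\bbG_m]$, and we write $\cM$ for the pullback too. We call $b$ \emph{transverse} if $\Delta(b)$ has only simple zeros, none of them at a node.

\begin{lemma}\label{lem_basic}
Let $C$ be smooth and connected, let $\deg L>0$, and let $b$ be transverse.
\begin{enumerate}
\item The monodromy group of $\cM$ is $\SL_2(\bbF_\ell)$. That of a non-trivial $\cM$-torsor on a dense open subset of $C$ is $\bbF_\ell^2\rtimes\SL_2(\bbF_\ell)$.
\item We have $H^0(C,\cM)=H^2(C,\cM)=0$. The space $V_b=H^1(C,\cM)$ has dimension $12h\deg L+4g(C)-4$, and a perfect symmetric pairing $\<\ ,\ \>$. If $\ell=2$, there is a canonical function $\mathsf q:V_b\to\bbZ/4$ with $\mathsf q(v+v')=\mathsf q(v)+\mathsf q(v')+2\<v,v'\>$.
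\item If $b\in U_L(\bbF_q)$, then $\Sel_\ell(E_b)=V_b^{\Fr}$ and $\varepsilon(E_b)=(-1)^{\dim\Sel_\ell(E_b)}$. For odd $\ell$, this sign is $\det(\Fr\mid V_b)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Inertia at a zero of $\Delta(b)$ acts by a transvection. A stable line would give a non-constant map $C\to X_0(\ell)$ missing one of the two cusps, which is impossible. An irreducible subgroup of $\SL_2(\bbF_\ell)$ containing a transvection is the whole group. The assertion about torsors follows from $H^1(\SL_2(\bbF_\ell),\bbF_\ell^2)=0$.

The sheaf $\cM$ is tame, and is the direct image of its generic fibre. The Euler characteristic formula and Poincar\'e duality \cite[Dualit\'e]{Del77} give the dimension and the pairing. Using $\ell$-power torsion, we see that $V_b$ is the reduction of a unimodular $\bbZ_\ell$-lattice $\widetilde V_b$. For $\ell=2$ we put $\mathsf q(v)=\<\tilde v,\tilde v\>\bmod4$, where $\tilde v$ is any lift.

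The N\'eron model has connected fibres, so $\Sel_\ell(E_b)=H^1(X,\cM)=V_b^{\Fr}$. Similarly, the corank of the $\ell^\infty$-Selmer group is the rank $\rho$ of $\widetilde V_b^{\Fr}$. As Frobenius is orthogonal, $\varepsilon(E_b)=\det(-\Fr\mid\widetilde V_b)=(-1)^\rho$. Finally $\rho\equiv\dim\Sel_\ell(E_b)\bmod2$, since $E_b(K)[\ell]=0$ and the Cassels--Tate pairing is alternating.
\end{proof}

Let $B^{\rm sm}\subset B$ be the complement of the singular locus of the divisor $\Delta=0$. Purity and Abhyankar's lemma give $T=H^1(B^{\rm sm},\cM)$. This equals $H^1([B^{\rm sm}/\bbG_m],\cM)$, because $\cM$ has no global sections. Thus a transverse section gives a map $T\to V_b$.

\begin{lemma}\label{lem_generic}
Let $\cT$ be an affine space of sections on a smooth connected curve $C$, and trivialize $L$ on a dense open $C'\subset C$. Suppose that evaluation at any two distinct points of $C'$ maps $\cT$ onto $B\times B$. Let $\beta$ be a geometric generic point of $\cT$.
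\begin{enumerate}
\item A connected finite \'etale cover of a dense open subset of $B$ remains connected after pullback by $\beta$.
\item The image of $\beta|_{C'}$ contains the generic point of every prime divisor of $B$. A class in $H^1(\kappa(B),E[\ell])$ lies in $T$ if its pullback is trivial on the inertia group of every point of $C'$.
\end{enumerate}
Consequently $T\to V_b$ is injective whenever $b$ is transverse and $\deg L>2g(C)$, and $\dim T\leq12h-4$.
\end{lemma}
\begin{proof}
Let $B'$ be the cover, and $Z$ its pullback to $C'\times\cT$. Away from the diagonal of $C'^2$, the scheme $Z\times_\cT Z$ is an affine bundle over an open subset of $C'^2\times B'^2$. It is therefore irreducible there, and so the geometric generic fibre of $Z\to\cT$ is irreducible.

The map $C'\times\cT\to B$ is smooth with geometrically irreducible fibres. The preimage of a prime divisor is thus a prime divisor, and the map between their inertia groups is onto. This preimage dominates $\cT$, by the hypothesis on two points. This proves the second part.

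By the first part, $T\to V_b$ is injective for generic $b$. It is a map of lisse sheaves on the connected space of transverse sections, so it is always injective. For the last assertion take $C=\bbP^1$ and $\deg L=1$; transverse sections exist by the next lemma.
\end{proof}

\begin{lemma}\label{lem_codim}
The condition that $\Delta(b)$ vanish to order $N\geq2$ at a given point has codimension at least $\max(2,N/12h)$ in the space of jets of $b$. In particular, if $1$-jets can be prescribed at each point, then a generic section is transverse. If $\deg L\geq\mu+2g$, then the sections on $X$ for which the multiple zeros of $\Delta(b)$ have total multiplicity at least $\mu$ form a set of codimension at least $\mu/24h$. (This set includes those with $\Delta(b)=0$.)
\end{lemma}
\begin{proof}
The bound $2$ holds since $\Delta$ is square-free. After a linear change of coordinates, $\Delta$ is monic of degree at most $12h$ in the first coordinate $b_1$. Fix the other coordinates in $\kappa[[t]]$. If $t^N\mid\Delta(b)$, then $b_1$ differs from one of the roots by an element of valuation at least $N/12h$. This leaves finitely many choices for $b_1\bmod t^{\lceil N/12h\rceil}$.

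For the last assertion, $\Delta(b)$ vanishes on a divisor $\sum N_x\,x$ of degree $\mu$ or $\mu+1$ with all $N_x\geq2$. The jets along this divisor are independent. Letting the points vary, we obtain codimension at least $\sum_x\max(1,N_x/12h-1)\geq\mu/24h$.
\end{proof}

Thorne's family consists of the plane cubics with affine equation
\begin{equation}\label{eqn_cubic} y(xy+2q_4)=x^3+p_2x^2+p_4x+p_6, \end{equation}
where $O,P,Q$ are the points at infinity. We give $p_2,p_4,q_4,p_6$ the weights $1,2,2,3$. The Weierstrass form has $h=1$, and $\Delta$ is a constant multiple of the discriminant of $x^4+p_2x^3+p_4x^2+p_6x+q_4^2$. It is square-free, since the discriminant of a monic quartic is irreducible and is not divisible by the constant term.

\begin{proposition}\label{prop_two_points}
For this family, $T=\bbF_\ell^2$ is spanned by the classes of $P$ and $Q$. If $\deg L>0$, there is a surjection $U_L(\bbF_q)\to\cX_L$ whose fibres all have $q-1$ elements.
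\end{proposition}
\begin{proof}
By \cite[\S2]{Tho16}, $\cX_L$ is the quotient of $U_L(\bbF_q)$ by $\bbF_q^\times$. A non-trivial stabilizer forces $p_2=p_6=0$ or $p_2=p_4=q_4=0$. Then $\Delta(b)$ is divisible by $q_4^2$ or $p_6^2$ respectively, so $b$ is not transverse.

Let $\pi:\cE\to B^{\rm sm}$ be the projective family. Its fibres are integral with at most one node, and $R^1\pi_*\mu_\ell=\cM$. Since $\pi$ has a section and $H^2(B^{\rm sm},\mu_\ell)=0$, the Leray spectral sequence gives
\[ T=\ker\big(\deg:H^2(\cE,\mu_\ell)\to\bbF_\ell\big). \]
Solving (\ref{eqn_cubic}) for $p_6$ shows that $\cE-(O\cup P\cup Q)$ is the complement in $\bbA^5$ of a set of codimension at least $2$. Its $H^1$ and $H^2$ vanish. By the Gysin sequence, the classes of $O,P,Q$ form a basis of $H^2(\cE,\mu_\ell)$.
\end{proof}

Thus Theorem \ref{thm_general} implies Theorem \ref{thm_moments}.

\section{Degenerations}\label{sec_degenerations}

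It is convenient to let $L$ vary. Fix a divisor of degree one on $X$, defined over $\bbF_q$, and let $X^\circ$ be the complement of its support. Rigidifying line bundles along this divisor gives a universal bundle on $X\times\Pic^d$. These bundles are compatible with twisting by divisors supported on $X^\circ$. For $d>2g$, let $A\to\Pic^d$ be the vector bundle of pairs $(L,b)$, and $U\subset A$ the open set where $b$ is transverse. By tameness, the spaces $V_b$ form a $\bbG_m$-equivariant lisse sheaf $V$ on $U$. It contains the constant sheaf $T$.

\subsection{Attaching tails}

Suppose given a family of nodal curves with a line bundle $L$, a point $s$ of its smooth locus over the base, and an integer $r\geq1$. Adjoin a parameter $\eta$ to the base. Blow up the ideal generated by $\eta^\ell$ and the ideal of $s$, and twist $L$ by the $r$-th power of the resulting invertible ideal. Nothing changes where $\eta\neq0$. Where $\eta=0$, the curve acquires a rational \emph{tail of degree $r$} at $s$, and $L$ becomes $L(-rs)$ on the old curve. A section on the new family maps to a section on the old one; we call it a \emph{lift}.

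Apply this construction repeatedly to $X\times\Pic^d$, with each point $s$ either fixed or varying freely in an open set. We always arrange that the degree stays greater than $2g$ on $X$ and positive on the tails. The sections form a vector bundle $\overline\cY$ over the base, and it maps to $A$. We call its open set $\cY$ of transverse sections a \emph{degeneration}. It is smooth over the affine space of the parameters $\eta$.

\begin{lemma}\label{lem_star}
The pullback of $V$ to the locus where every $\eta\neq0$ extends to a lisse sheaf $V$ on $\cY$. Suppose that the curve at $z\in\cY$ consists of a central component $C_*$ and further components $C_\nu$ attached to it at points $s_\nu$. Put
\[ \Phi_\nu=H^1_c(C_\nu-s_\nu,\cM),\qquad\Psi=H^1_c(C_*-\{s_\nu\}_\nu,\cM),\qquad M_\nu=\cM_{s_\nu}. \]
These embed in $V_z$, and there is an exact sequence
\[ 0\to\textstyle\bigoplus_\nu\Phi_\nu\to V_z\xrightarrow{\res}H^1(C_*-\{s_\nu\}_\nu,\cM)\to0. \]
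The $\Phi_\nu$ are mutually orthogonal, and $\Phi_\nu$ has radical $M_\nu$. The orthogonal complement of $\bigoplus\Phi_\nu$ is $\Psi$, which has radical $\bigoplus M_\nu$ and quotient $H^1(C_*,\cM)$. Finally, $T$ meets $\bigoplus\Phi_\nu$ and each $\Phi_\nu^\perp$ trivially.
\end{lemma}
\begin{proof}
Near a node $xy=\epsilon$ the sheaf $\cM$ is lisse. Its nearby cycles there are $M_\nu$ and $M_\nu(-1)$, in degrees $0$ and $1$, with trivial inertia action. Inertia therefore acts on $V$ through an elementary abelian $\ell$-group, and acts trivially once $\epsilon=\eta^\ell$. Purity gives the extension.

The fibre $V_z$ is the first cohomology of the nearby cycles. These restrict, on each component, to the derived direct image of $\cM$ from the complement of the nodes. Excision and Lemma \ref{lem_basic} give the embeddings and the sequence. Classes with disjoint supports are orthogonal, so $\Psi=(\bigoplus\Phi_\nu)^\perp$ by counting dimensions. Duality on each component gives the radicals. The last assertion holds because $T$ injects into the cohomology of every component, by Lemma \ref{lem_generic}.
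\end{proof}

In particular, $M_\nu^\perp=\Phi_\nu+\Phi_\nu^\perp$. The spaces $\Phi_\nu$ and $M_\nu$ form lisse subsheaves of $V$ wherever $C_\nu$ persists as a component with a single node.

\begin{lemma}\label{lem_moving}
Let $J$ be a set of tails to which no further tails are attached, and let $D\subset\cY$ be the locus where they are all present. Deleting them maps $D$ to another degeneration, with sheaf $V'$. On $D$ there is an exact sequence
\[ 0\to\textstyle\bigoplus_{\nu\in J}M_\nu\to(\bigoplus_{\nu\in J}\Phi_\nu)^\perp\to V'\to0. \]
Over the points considered in Lemma \ref{lem_star}, the preimage of $v\in V'$ is the product of the fibres of the torsor $\res(v)$ at the points $s_\nu$, $\nu\in J$. This identification is compatible with variation of the tails and of the points $s_\nu$.
\end{lemma}
\begin{proof}
Where the remaining curve is smooth, the middle term classifies $\cM$-torsors on it with trivializations at the $s_\nu$. This proves the lemma on a dense open subset of $D$.

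An \'etale local section $v$ of $V'$ defines a torsor on the family of smooth curves, since torsors have no automorphisms. Its ramification along a component of a singular fibre is an invariant section of $\cM(-1)$, and so is zero. By purity the torsor extends away from the nodes and the zeros of $\Delta$. On the central component it gives $\res(v)$. As $D$ is smooth, both assertions extend from the dense open subset.
\end{proof}

\subsection{Separating the multiple zeros}

\begin{lemma}\label{lem_product}
There is an integer $\lambda$, depending only on $\ell$ and the weights, with the following property. Let $b\in A(\kappa)$ have $\Delta(b)\neq0$. Let $x$ run over the multiple zeros of $\Delta(b)$, with multiplicities $\mu_x$, and suppose that $\lambda\sum\mu_x\leq d-2g$. Let $S$ be the strict localization of $A$ at $b$. Then there are strict localizations $S_x$ of affine spaces, dense open subsets $U_x\subset S_x$, and a formally smooth map $S\to\prod S_x$ such that:
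\begin{enumerate}
\item $U_S=U\times_AS$ is the preimage of $\prod U_x$, and $V|_{U_S}$ comes from a representation of $\prod\pi_1(U_x)$.
\item For tails of degree one attached at distinct points near $x$, the space of lifts which are transverse near $x$ and on the tails is pulled back from $S_x$, together with the sections on the tails.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $\lambda>\max w_i$, to be increased below. Choose a coordinate $t$ and a trivialization of $L$ near $x$, and write $b$ also for the universal section. On the strict localization $X_x$ of $X\times S$ at $x$, the function $\Delta(b)$ is a unit times a monic polynomial $R_x(t)$ of degree $\mu_x$. Weierstrass division gives
\[ b=b_x+R_x^\lambda b'_x,\qquad\deg b_x<\lambda\mu_x. \]
Let $S_x$ be the strict localization of the space of such polynomials $b_x$. To first order, $R_x$ depends only on $b\bmod t^{\mu_x}$. So the differential of $b\mapsto b_x$ is reduction modulo $t^{\lambda\mu_x}$ followed by a unipotent map. These jets are independent, which gives smoothness. Since $\Delta(b_x)$ is also a unit times $R_x$, we take $U_x$ to be the locus where $R_x$ is separable.

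A lift of $b$ gives a lift of $\Delta(b)$, hence of $R_x$, and hence a lift of $R_x^\lambda b'_x$ which vanishes on the tails. Subtracting it gives a lift of $b_x$ with the same restriction to the tails and the same discriminant divisor. The process is reversible. This proves the second part.

We next claim that $b$ and $b_x$ give isomorphic sheaves $E[\ell]$ on $X_x-\{R_x=0\}$, if $\lambda$ is large in terms of $\ell$. Over $\bbZ[1/6\ell][c_4,c_6,c'_4,c'_6]$, consider the normalized scheme of isomorphisms between the $\ell$-torsion of the two Weierstrass curves. It is finite, has a section over the diagonal, and is \'etale where $\Delta\Delta'\neq0$. Its Jacobian ideal thus contains a fixed power of $\Delta\Delta'$. We now use the Newton lemma of Tougeron and Elkik \cite{Elk73}: over an excellent henselian local domain, if the Jacobian ideal contains $R^a$ for a non-zero non-unit $R$, then a solution modulo $R^{2a+1}$ yields a true solution. This proves the claim.

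Let $\cM'$ be the direct image of $E[\ell]$ on $X\times S$ from the locus $\Delta\neq0$. It equals $\cM$ over $U_S$. By the claim and smooth base change, $\cM'|_{X_x}$ is pulled back from the corresponding sheaf for $b_x$. It is universally locally acyclic over $S$ away from the finite $S$-schemes $R_x=0$. Writing $\pi:X\times S\to S$, proper base change gives a triangle
\[ N\to R\pi_*\cM'\to\textstyle\bigoplus_x\cZ_x\to N[1], \]
where $N$ is constant and $\cZ_x$ is the complex of vanishing cycles at $x$. By a theorem of Deligne, vanishing cycles commute with every base change when the locus where universal local acyclicity fails is quasi-finite over the base (\cite[6.1]{Org06}; see \cite[1.7(c)]{Ill17}). Thus $\cZ_x$ is pulled back from $S_x$. So is the map $\cZ_x\to N[1]$, because smooth morphisms are locally acyclic.

Push out the triangle along a projection $N\to H^1(N)[-1]$. We get the Baer sum of extensions $\cZ'_x$ of $\cZ_x$ by $H^1(N)[-1]$, each pulled back from $S_x$. Over $U_S$, the sheaf $V$ embeds in the first cohomology of this sum, which is a quotient of $\bigoplus H^1(\cZ'_x)$. Hence $V$ is trivialized by a product of finite \'etale covers of the $U_x$. Finally, $\pi_1(U_S)\to\prod\pi_1(U_x)$ is onto, by smooth base change and the K\"unneth formula in degree zero.
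\end{proof}

\section{Interlude on the Weil representation}\label{sec_weil}

From now on $d$ is large. Let $\cF$ be the lisse sheaf of $\Lambda$-valued functions on $V^k$. We use the same name for its extension to any degeneration.

\subsection{Invariant functions and projectors}

Fix a primitive $\ell$-th root of unity $\zeta$. Let $\bbS=\bbF_\ell^k\oplus\bbF_\ell^k$ with its standard symplectic form $\omega$, and let $\sigma_1,\dots,\sigma_k$ be the basis of the second summand $\fra_0$. An element $(v',v'')$ of $V\otimes\bbS=V^k\oplus V^k$ acts on the fibres of $\cF$ by
\[ (W(v',v'')f)(v)=\zeta^{\sum_i\<v''_i,v_i\>}f(v+v'). \]
The commutator of $W(v\otimes\sigma)$ and $W(v'\otimes\sigma')$ is $\zeta^{\<v,v'\>\omega(\sigma,\sigma')}$.

If $M\subset V$ is isotropic, then $W$ is a representation of $M\otimes\bbS$. We index its eigenspaces by $u\in\Hom(M,\bbS)$, the eigenvalue of $W(x\otimes\sigma)$ being $\zeta^{\omega(u(x),\sigma)}$. By the Stone--von Neumann theorem, each eigenspace is irreducible under $W(M^\perp\otimes\bbS)$.

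Consider three kinds of unitary operator: substitutions by $\mathrm{GL}_k(\bbF_\ell)$, the Fourier transform in $v_1$, and multiplication by $\zeta^{\<v_1,v_1\>/2}$ (by $\sqrt{-1}^{\,\mathsf q(v_1)}$ if $\ell=2$). They commute with monodromy, including Frobenius. Each conjugates $W(v\otimes\sigma)$ to a multiple of $W(v\otimes\alpha\sigma)$ for some $\alpha\in\mathrm{Sp}(\bbS)$, and these elements $\alpha$ generate $\mathrm{Sp}(\bbS)$. For each Lagrangian $\fra\subset\bbS$, choose a product $\gamma_\fra$ of these operators which carries $\fra$ to $\fra_0$. Put
\[ \Gamma=\{W(\tau,0)\gamma_\fra:\tau\in T^k,\ \fra\text{ Lagrangian}\},\qquad|\Gamma|=|T|^k\prod_{i=1}^k(\ell^i+1). \]
For $\gamma\in\Gamma$, put $\theta_\gamma=\gamma^{-1}\mathbf 1_{\{0\}}$. This is a global section of $\cF$. For a subspace $\Phi\subset V$, let $\pi(\Phi)$ be multiplication by the indicator function of $(\Phi^\perp)^k$, and put $\pi_\gamma(\Phi)=\gamma^{-1}\pi(\Phi)\gamma$. This is the projector onto the simultaneous eigenspace of $W(\Phi\otimes\fra)$ containing $\theta_\gamma$.

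Suppose now that tails $C_1,\dots,C_k$ are present. Let $e$ be the product of $\pi(\Phi_1+\dots+\Phi_k)$ with the projector onto the sum of those eigenspaces for $(\bigoplus M_i)\otimes\bbS$ which satisfy $u(M_i)=\bbF_\ell\sigma_i$ for all $i$. Concretely, the image of $e$ consists of the functions supported on $((\sum\Phi_i)^\perp)^k$ which have the following property for each $i$. They are invariant under translation of $v_j$ by $M_i$ for $j\neq i$, and have sum zero under translation of $v_i$ by $M_i$. Put $e^\gamma=\gamma^{-1}e\gamma$.

The projectors $\pi_\gamma(\Phi)$ and $e^\gamma$ are linear combinations of operators in $W(\Phi\otimes\bbS)$ and $W((\sum\Phi_i)\otimes\bbS)$ respectively. Projectors attached to orthogonal subspaces therefore commute.

\begin{lemma}\label{lem_projectors}
In the situation of Lemma \ref{lem_star}, suppose that $C_*=X$ and that the tails have degree one and include $C_1,\dots,C_k$. Let $\gamma\neq\gamma'$ be elements of $\Gamma$.
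\begin{enumerate}
\item The images of $\pi_\gamma(\Psi)$ and $\pi_{\gamma'}(\Psi)$ intersect trivially.
\item We have $e^{\gamma'}\pi_\gamma(\Phi_1+\dots+\Phi_k)=0$, while $e^\gamma\theta_\gamma\neq0$.
\end{enumerate}
In particular, the $\theta_\gamma$ are linearly independent.
\end{lemma}
\begin{proof}
It is clear that $e\mathbf 1_{\{0\}}\neq0$. Suppose first that $\gamma,\gamma'$ have the same Lagrangian $\fra$. After conjugating by $\gamma_\fra$, we are comparing functions with disjoint supports, since $T\cap\Psi^\perp=T\cap\Phi_1^\perp=0$.

Now suppose that the Lagrangians $\fra,\fra'$ differ. As $\Psi$ is not isotropic, $W(\Psi\otimes\fra)$ and $W(\Psi\otimes\fra')$ have no common eigenvector. For the second part, conjugate so that $\gamma'=1$ and $\fra\neq\fra_0$. The character by which $M_i\otimes\fra$ acts on $\theta_\gamma$ is invariant under monodromy. Moving the tail along $X$ gives monodromy $\SL_2(\bbF_\ell)$ on $M_i$, so this character is trivial. Hence every $u$ occurring in the image of $\pi_\gamma(\sum\Phi_i)$ takes values in $\fra$. But every $u$ occurring in the image of $e$ has image $\fra_0$.
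\end{proof}

Write $\cF=\cF^0\oplus\cF'$, where $\cF^0$ is the constant sheaf spanned by the $\theta_\gamma$ and $\cF'$ is its orthogonal complement.

\subsection{Invariants near a non-minimal point}

Put $r=2k+3$. We show that the projectors $e^\gamma$ detect every function which is invariant near a sufficiently non-minimal equation.

\begin{proposition}\label{prop_local}
Let $t\in X^\circ$. Let $b\in A(\kappa)$ be the image of a transverse section $b'$ for $L(-rt)$ with $\Delta(b')(t)\neq0$, and let $S$ be the strict localization of $A$ at $b$. Let $D$ be the space of transverse sections on $X$ with $k$ tails of degree one attached, pulled back to the strict localization of $A\times X^k$ at $(b,t,\dots,t)$. Then the map
\[ H^0(U_S,\cF)\to\bigoplus_{\gamma\in\Gamma}H^0(D,e^\gamma\cF),\qquad f\mapsto(e^\gamma f)_\gamma, \]
is injective. If $\ell$ is odd, the monodromy group of $V$ on $U_S$ contains a reflection.
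\end{proposition}
Here $f$ is extended to $D$ across the degeneration containing it. This is possible because degenerations are smooth.

\begin{proof}
Form a degeneration $\cW$ by attaching a tail $C_*$ of degree $r$ at $t$, and then attaching tails $C_1,\dots,C_{2k+1}$ of degree one to $C_*$. Let $\Sigma\subset\cW$ be the locus of points over $b$ at which all nodes are present. It is a non-empty open subset of an affine bundle over a configuration space, so it is connected. On $\Sigma$ we apply Lemma \ref{lem_star} with central component $C_*$, now of degree $2$, and with $C_0=X$.

Let $G$ be the monodromy group of $V$ on $\cW\times_AS$, based at a point $z\in\Sigma$. It is contained in the monodromy group on $U_S$. We first construct some of its elements.

\medskip\noindent\emph{Claim 1. Let $\nu\geq1$, $x\in M_\nu$ and $y\in(\Phi_0+\Phi_\nu+T)^\perp$. There is $g_{x,y}\in G$ which acts on $M_\nu^\perp$ by $v\mapsto v+\<v,y\>x$.}

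We may move $z$ in the connected locus over $b$ where the nodes $0$ and $\nu$ persist. So we may suppose that the other nodes are smoothed, and that the section $\beta$ on $C_*$ is generic among those with the given value at $s_0$. Lemma \ref{lem_generic} applies to these sections on $C_*-s_0=\bbA^1$.

Fix generic polynomials $a_i(u)$ of degree less than $w_i$. For $\xi$ in a dense open subset of $B$, the polynomials $\xi_iu^{w_i}+a_i(u)$ define a transverse tail with value $\xi$ at its node. The spaces $\Phi_\nu$ of these tails form a local system on that open subset. Let $G_1$ be its monodromy group.

Now attach the tail with $\xi=\beta(s)$ at a variable point $s$ of a dense open $C'\subset\bbA^1$. By Lemma \ref{lem_generic}, $\pi_1(C')$ maps onto $G_1$. Let $N$ be the kernel. In the sequence $0\to M_\nu\to\Phi_\nu^\perp\to V'\to0$ of Lemma \ref{lem_moving}, the quotient is constant on $C'$. Thus $N$ acts trivially on $\Phi_\nu$, and acts on $\Phi_\nu^\perp$ through a subgroup of $\Hom(V',M_\nu)$. This subgroup is stable under $\SL(M_\nu)$, so it equals $\Hom(V'/V_0,M_\nu)$ for some subspace $V_0$.

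If $v\in V_0$, then $N$ acts trivially on the torsor $\res(v)$. This torsor therefore comes from $H^1(G_1,E[\ell])$. It is defined on all of $\bbA^1$, so it comes from $T$ by Lemma \ref{lem_generic}. Hence $V_0\subset\Phi_0+T$, and the claim follows.

\medskip\noindent\emph{Claim 2. Let $\nu\geq1$. There is $g_\nu\in G$ which fixes a hyperplane pointwise, fixes $M_{\nu'}$ pointwise for all $\nu'\neq\nu$, and satisfies $\<g_\nu x,x\>\neq0$ for some $x\in M_\nu$.}

Choose $z'\in\overline\cW$ in the closure of $\Sigma$ such that $\Delta$ has a simple zero on both branches at $s_\nu$, and the section is otherwise transverse. Such a point exists. Indeed, the values at $\infty$ of transverse sections of degree one on $\bbP^1$ form an open set meeting $\Delta=0$, and a generic section on $C_*$ passes through the generic point of each component of $\Delta=0$.

Consider the local monodromy group at $z'$, transported to $z$ within $\Sigma$. It fixes $M_{\nu'}$ for $\nu'\neq\nu$, since these classes come from the curve at $z'$. It does not fix $M_\nu$, since moving the value at $s_\nu$ around $\Delta=0$ gives a transvection. By purity, it is generated by inertia groups of divisors outside $\cW$.

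At the generic point of such a divisor the curve is smooth, and $\Delta$ has one double zero, with a nodal fibre. The stalk of $\cM$ there has dimension one, so there are no vanishing cycles in degree zero. The first cohomology of this curve thus injects into $V$, and the Euler characteristic formula shows that it has codimension at most one. So the inertia group fixes a hyperplane.

Some element $g_\nu$ of one of these inertia groups moves some $x\in M_\nu$. If its fixed space is $y^\perp$, then $g_\nu x-x=ay$ with $a\neq0$ and $\<x,y\>\neq0$. Hence $\<g_\nu x,x\>\neq0$, which proves the claim. For odd $\ell$, the isometry $g_\nu$ is a reflection.

\medskip
Let $f\in\cF_z$ be non-zero and $G$-invariant. We will find $\gamma$ with $e^\gamma f\neq0$, where $e^\gamma$ is formed with $C_1,\dots,C_k$. This suffices, since smoothing all the other nodes gives a generization of $z$ which maps to $D$. Put
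\[ M=\bigoplus_{\nu=k+1}^{2k}M_\nu,\qquad Y=\Big(\Phi_0+T+\sum_{\nu=k+1}^{2k}\Phi_\nu\Big)^\perp,\qquad Y'=Y\cap\Phi_{2k+1}^\perp. \]
The space $Y'$ contains $\Psi\cap T^\perp$, and the form on $\Psi$ has rank $24h-4>2\dim T$. So neither $Y'$ nor $Y$ is isotropic.

We first find a non-zero eigencomponent $f_u$ of $f$ for $M\otimes\bbS$ with $\dim u(M)\geq k$. Suppose that $f'$ is a non-zero component for $M_{k+1},\dots,M_{\nu-1}$, whose index has image $\fra'$ of dimension less than $k$. Then $f'$ is fixed by $g_\nu$. Suppose that every component of $f'$ for $M_\nu$ has $u(M_\nu)\subset\fra'$. Then $f'$ is fixed by $W(M_\nu\otimes\fra'^\perp)$, and hence also by $W(g_\nu M_\nu\otimes\fra'^\perp)$. These operators do not all commute, since $\fra'^\perp$ is not isotropic. This contradiction shows that the dimension can be increased at each step until it reaches $k$.

Put $\fra=u(M)$. For $k<\nu\leq2k$, $x\in M_\nu$ and $y\in Y$, the element $g_{x,y}$ fixes $M$ pointwise, and so fixes $f_u$. On the $u$-eigenspace, it conjugates the operators $W(M^\perp\otimes\bbS)$ in the same way as $W(y\otimes u(x))$ does. By Schur's lemma the two operators are proportional there. Thus $f_u$ is an eigenvector for all of $W(Y\otimes\fra)$. As $Y$ is not isotropic, $\fra$ is isotropic, and therefore Lagrangian. It follows that $f''=\gamma_\fra f_u$ is supported on a single coset of $(Y^\perp)^k$.

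Let $v$ lie in the support of $f''$. For $0\neq x\in M_{2k+1}$ and $y\in Y'$, the element $g_{x,y}$ fixes $f''$. So $g_{x,y}^{\pm1}v_i-v_i\in Y^\perp$ for each $i$. Choose $y,y'\in Y'$ with $\<y',y\>=1$. Then
\[ \<v_i,x\>=\<v_i,g_{x,y}y'-y'\>=0, \]
so $v_i\in M_{2k+1}^\perp$. For any $y\in Y'$ we now get $\<v_i,y\>x\in Y^\perp$. Since $x\notin Y^\perp$ by Lemma \ref{lem_star}, this gives $v_i\in Y'^\perp\subset T+(\Phi_1+\dots+\Phi_k)^\perp$.

There is therefore $\gamma=W(\tau,0)\gamma_\fra$ such that $\gamma f_u$ is non-zero at a point of $((\Phi_1+\dots+\Phi_k)^\perp)^k$. Since $(M_1+\dots+M_k)\cap Y^\perp=0$, this is the only point of the support in its coset modulo $(M_1+\dots+M_k)^k$. Hence $e^\gamma f_u\neq0$. Finally, $e^\gamma$ commutes with the projection $f\mapsto f_u$, so $e^\gamma f\neq0$.
\end{proof}

\section{Vanishing of cohomology}\label{sec_vanishing}

For odd $\ell$, let $\sgn$ be the rank one $\Lambda$-sheaf on $U$ given by the character $\det V$, which takes values in $\pm1$.

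\begin{theorem}\label{thm_vanishing}
There is $c>0$, depending only on $\ell,k,h$ and the weights, such that the following holds for all large $d$. If $\psi$ is a rank one local system of finite order on $\Pic^d$ and $i<cd$, then $H^i(U,\cF'\otimes\psi)=0$. If $\ell$ is odd, then also $H^i(U,\sgn\otimes\psi)=0$.
\end{theorem}

The proof occupies this section. With $\lambda$ as in Lemma \ref{lem_product}, put
\[ m=\left\lfloor\frac d{2\lambda(12hr+2)}\right\rfloor,\qquad m_0=\left\lfloor\frac m{4|\Gamma|}\right\rfloor. \]
We call a degree $i$ \emph{low} if $i+1<\min(m/24h,m_0/2)$. We will prove vanishing in all low degrees.

\subsection{Restriction to non-minimal equations}

Fix distinct points $t_1,\dots,t_m\in X^\circ$. Let $H\subset A$ be the subbundle of sections $b$ which come from a section $b'$ for $L(-r\sum t_j)$. We call $j$ \emph{good} for $b$ if $\Delta(b')(t_j)\neq0$.

By Lemma \ref{lem_codim}, there is an open $H^\circ\subset H$, with complement of codimension at least $m/24h$, on which two conditions hold: at least $m/2$ indices are good, and the multiple zeros of $\Delta(b')$ have total multiplicity less than $m$. The multiple zeros of $\Delta(b)$ then have total multiplicity at most $(12hr+2)m$. So Lemma \ref{lem_product} applies at every $b\in H^\circ$.

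\begin{lemma}\label{lem_lefschetz}
Let $\cG$ be a $\bbG_m$-equivariant lisse sheaf on $U$, and let $\cK$ be its derived direct image on $A$. Then $H^i(U,\cG)\to H^i(H^\circ,\cK)$ is injective in low degrees.
\end{lemma}
\begin{proof}
The group $\bbG_m$ contracts both $A$ and $H$ to the zero section. So $R\Gamma(A,\cK)\to R\Gamma(H,\cK)$ is an isomorphism. We have $\cK\in{}^pD^{\geq\dim A}$. Restriction to a Cartier divisor lowers perverse degree by at most one, so $\cK|_H\in{}^pD^{\geq\dim H}$. Its cohomology with supports in a closed subset of codimension $a$ therefore has degree $\geq a$.
\end{proof}

Let $b\in H^\circ(\kappa)$. In the notation of Lemma \ref{lem_product}, let $G_x$ be the image of $\pi_1(U_x)$ acting on $V$. If $j$ is good, choose a geometric point of $S$ lying over the closed point of $S_{t_j}$, and over $U_x$ for all $x\neq t_j$. This point satisfies the hypothesis of Proposition \ref{prop_local}, and near it everything is pulled back from the factor at $t_j$. \emph{Both conclusions of Proposition \ref{prop_local} therefore hold for the factor at each good $t_j$.}

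This already proves the theorem for $\sgn\otimes\psi$. By the K\"unneth formula, the stalk of its derived direct image at $b$ is $\bigotimes_xR\Gamma(U_x,\sgn)$. Each good factor has degree $\geq1$, so the stalk has degree $\geq m/2$. Now apply Lemma \ref{lem_lefschetz}.

\subsection{A diagram of sheaves}

Put $I=\{1,\dots,m\}$. Let $\cY$ be the degeneration with tails of degree one indexed by $\nu\in I\times\{1,\dots,k\}$, attached at distinct variable points $s_\nu\in X^\circ$. There is a map $\rho:\cY\to A\times X^{mk}$. Let $\mathbf t\in X^{mk}$ be the point with $s_{(j,i)}=t_j$. Let $\cN$ be the derived direct image of $\Lambda$ from the open subset of $\cY$ where every $\eta_\nu\neq0$. For a complex $\cG$ on $\cY$, define
\begin{align*}
\Glob(\cG)&=R\Gamma(\cY,\cG\otimes\cN\otimes\psi),\\
\Loc(\cG)&=R\Gamma\big(H^\circ\times\{\mathbf t\},R\rho_*(\cG\otimes\cN\otimes\psi)\big).
\end{align*}
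There is a natural restriction map $\Glob\to\Loc$. The open subset where every $\eta_\nu\neq0$ is the product of $U$, a configuration space and a torus. By the K\"unneth formula and Lemma \ref{lem_lefschetz}, the composite
\begin{equation}\label{eqn_injective} H^i(U,\cF'\otimes\psi)\to H^i\Glob(\cF')\to H^i\Loc(\cF') \end{equation}
is injective in low degrees.

For $J\subset I$, let $D_J\subset\cY$ be the closed subset where the tails $(j,i)$ with $j\in J$ are present. For $j\in J$, the tails $(j,1),\dots,(j,k)$ define projectors $e^\gamma_j$ on $\cF|_{D_J}$. Projectors with different $j$ commute.

Let $\cP$ be the set of maps $\varphi:J\to\Gamma$, with $J\subset I$, ordered by extension. Put
\[ \cG_\varphi=\Big(\prod_{j\in J}e_j^{\varphi(j)}\Big)\cF|_{D_J}, \]
regarded as a sheaf on $\cY$. Restriction followed by projection makes $\cG$ a functor on $\cP$, with $\cG_\emptyset=\cF$. For $\cP_1\subset\cP$, let $C(\cP_1,\cG)$ be the standard complex computing the derived limit over $\cP_1$. Its terms are $\prod_{\varphi_0<\dots<\varphi_a}\cG_{\varphi_a}$, in degree $a\geq0$.

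Let $\cP_0\subset\cP$ consist of the non-empty maps all of whose non-empty fibres have at least $m_0$ elements.

\begin{lemma}\label{lem_resolution}
The map $\Loc(\cF)\to\Loc C(\cP_0,\cG)$ is an isomorphism on cohomology in low degrees.
\end{lemma}
\begin{proof}
Let $\cP_1$ consist of the maps having some fibre with at least $m_0$ elements. Each element of $\cP_1$ has a largest element of $\cP_0$ below it. So $C(\cP_1,\cG)\to C(\cP_0,\cG)$ is a quasi-isomorphism. Adjoin the remaining elements of $\cP$ to $\cP_1$ in decreasing order. This exhibits the fibre of $\cF\to C(\cP_1,\cG)$ as an iterated extension of the complexes
\[ \cT_\varphi=\fib\big(\cG_\varphi\to C(\cP_{>\varphi},\cG)\big),\qquad\varphi\notin\cP_1. \]
The domain $J$ of such a map has fewer than $m/4$ elements. It suffices to show that the stalk of $R\rho_*(\cT_\varphi\otimes\cN)$ at $(b,\mathbf t)$ has degree $\geq m/4$, for every $b\in H^\circ(\kappa)$.

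By Lemma \ref{lem_product}, over the strict localization at $(b,\mathbf t)$ the space $\cY$ is pulled back from a product $\prod_x\cY_x$ by a formally smooth map. The factor $\cY_{t_j}$ carries the tails $(j,i)$, and $\cY_x=U_x$ for the other $x$. The sheaf $\cF$ comes from a representation $F$ of $\prod G_x$.

On the corresponding product of covers, $e_j^\gamma$ is a locally constant function with values in $\End(F)$, defined over $D_{\{j\}}$. It depends only on the factor at $t_j$, because the covers of the other factors are connected. Its values thus commute with $G_x$ for $x\neq t_j$, and with the values of $e_{j'}^{\gamma'}$ for $j'\neq j$. For each $x$, form the algebra generated by $G_x$ and, if $x=t_j$, by the values of all the $e^\gamma_j$. These algebras commute and are closed under adjoints. So $F$ is a direct sum of tensor products of modules over them.

By the K\"unneth formula, the diagram of stalks of $R\rho_*(\cG_\varphi\otimes\cN)$ is a direct sum of diagrams
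\[ \varphi\mapsto N\otimes\bigotimes_{j\in J}N_j^{\varphi(j)}\otimes\bigotimes_{j\notin J}N_j. \]
Here all the complexes have degree $\geq0$, and the transition maps are induced by maps $N_j\to N_j^\gamma$. The corresponding summand for $\cT_\varphi$ is
\[ N\otimes\bigotimes_{j\in J}N_j^{\varphi(j)}\otimes\bigotimes_{j\notin J}\fib\Big(N_j\to\bigoplus_\gamma N_j^\gamma\Big). \]
If $j$ is good, then $N_j\to\bigoplus_\gamma N_j^\gamma$ is injective on $H^0$ by Proposition \ref{prop_local}. Its fibre then has degree $\geq1$. At least $m/4$ good indices lie outside $J$, and the lemma follows.
\end{proof}

We next isolate the contribution of the constant sections. On $D_J$, let $\Psi_J$ be the orthogonal complement of the sum of the $\Phi_{(j,i)}$ with $j\in J$. Put
\[ \cG^\gamma_J=\Big(\prod_{j\in J}e^\gamma_j\Big)\pi_\gamma(\Psi_J)\cF|_{D_J}. \]
After conjugating by $\gamma$, its sections are functions on $(\Psi_J\cap\Psi_J^\perp)^k=(\bigoplus M_\nu)^k$. Hence
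\begin{equation}\label{eqn_trivial} \cG^\gamma_J\cong\bigotimes_{j\in J}\bigotimes_{i=1}^k\Fun_0(M_{(j,i)}),\qquad\cG^\gamma_\emptyset=\Lambda\theta_\gamma. \end{equation}
The transition maps for $J\subset J'$ tensor with the projection of $\mathbf 1_{\{0\}}$ in each new factor. These projections are non-zero.

For $\varphi\in\cP_0$ with domain $J$, put $\cG^0_\varphi=\cG_J^\gamma$ if $\varphi$ is constant with value $\gamma$, and $\cG^0_\varphi=0$ otherwise. This is a subfunctor of $\cG$. Indeed, the spaces $\Phi_\nu$ of any new tails lie in $\Psi_J$, so by Lemma \ref{lem_projectors} a new projector with a different label kills $\cG^\gamma_J$. For the same reason, the map $\cF\to C(\cP_0,\cG)$ sends $\cF^0$ into $C(\cP_0,\cG^0)$.

\begin{lemma}\label{lem_constant}
The map $\Loc(\cF^0)\to\Loc C(\cP_0,\cG^0)$ is an isomorphism on cohomology in low degrees.
\end{lemma}
\begin{proof}
It is induced by the direct sum over $\gamma$ of the maps
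\[ \cG^\gamma_\emptyset\to C(\{J:|J|\geq m_0\},\cG^\gamma). \]
Repeat the proof of Lemma \ref{lem_resolution} with a single label. The tensor product decomposition is given by (\ref{eqn_trivial}). Injectivity on $H^0$ at a good index holds because the space $D$ of Proposition \ref{prop_local} is non-empty.
\end{proof}

\subsection{Moving the tails}

\begin{lemma}\label{lem_configuration}
Let $Z_\nu\to X$ be finitely many smooth morphisms of finite type, and let $\mathcal H_\nu$ be a lisse sheaf on $Z_\nu$. Suppose that $H^0(Z_\nu,\mathcal H_\nu)=0$ for at least $a$ indices. On the open subset of $\prod Z_\nu$ where the images in $X$ are distinct, the cohomology of $\boxtimes_\nu\mathcal H_\nu$ has degree $\geq a/2$.
\end{lemma}
\begin{proof}
We prove this with any set of pairs required to have distinct images, by induction on the number of pairs. With no pairs, use the K\"unneth formula. Imposing one more pair $\{\nu,\nu'\}$ removes a smooth divisor. This divisor is a space of the same kind, with two factors replaced by $Z_\nu\times_XZ_{\nu'}$ and with $a$ replaced by $a-2$. The Gysin sequence completes the induction.
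\end{proof}

\begin{proposition}\label{prop_moving}
For every $\varphi\in\cP_0$, the complex $\Glob(\cG_\varphi/\cG^0_\varphi)$ has degree $\geq m_0/2$.
\end{proposition}
\begin{proof}
Let $J$ be the domain of $\varphi$, and let $D_J^\circ\subset D_J$ be the open subset where no other tails are present. The restriction of $\cN$ to $D_J$ is the derived direct image of $\Lambda$ from $D_J^\circ$, tensored with a constant complex of degree $\geq0$. So it suffices to consider cohomology on $D_J^\circ$.

For $\gamma$ in the image of $\varphi$, put
\[ \mathcal H^\gamma=(1-\pi_\gamma(\Psi_J))\Big(\prod_{\varphi(j)=\gamma}e_j^\gamma\Big)\cF|_{D_J^\circ}. \]
The projectors $1-\pi_\gamma(\Psi_J)$ define a map $\cG_\varphi\to\bigoplus_\gamma\mathcal H^\gamma$ with kernel $\cG^0_\varphi$. This holds by definition if $\varphi$ is constant, and by the first part of Lemma \ref{lem_projectors} otherwise. By semisimplicity, it is enough to show that $R\Gamma(D_J^\circ,\mathcal H^\gamma\otimes\psi)$ has degree $\geq m_0/2$. We conjugate so that $\gamma=1$.

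Put $J_0=\varphi^{-1}(\gamma)$. Consider the smooth map on $D_J^\circ$ which deletes the tails $\nu=(j,i)$ with $j\in J_0$. Along a fibre, the line bundle and section on the remaining curve are fixed. Let $Z_\nu$ be the space of choices of a point $s_\nu$, away from the zeros of $\Delta$ and the points that are held fixed, together with a transverse tail at $s_\nu$. It is open in an affine bundle over an open subset of $X$. The fibre is the open subset of $\prod Z_\nu$ where the $s_\nu$ are distinct. By Lemma \ref{lem_moving}, the restriction of $\mathcal H^\gamma\otimes\psi$ to this fibre is
\[ \bigoplus_{\substack{v\in V'^k\\ \res(v)\neq0}}\ \mathop{\boxtimes}_{\nu=(j,i),\ j\in J_0}\Big(\Fun_0\big(\res(v_i)_{s_\nu}\big)\otimes\psi_X\Big), \]
where $\psi_X$ is the pullback of $\psi$ by an Abel--Jacobi map.

In each summand some $\res(v_i)$ is non-zero. By Lemma \ref{lem_basic}, monodromy is doubly transitive on this torsor. So $\Fun_0(\res(v_i))$ is irreducible of rank $\ell^2-1>1$, and no twist of it by a character has invariants on $Z_\nu$. This applies to the factor $(j,i)$ for every $j\in J_0$, and $|J_0|\geq m_0$. By Lemma \ref{lem_configuration}, the cohomology of each fibre has degree $\geq m_0/2$. The same follows for $D_J^\circ$, by Poincar\'e duality and the Leray spectral sequence with compact supports.
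\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_vanishing}]
Let $i$ be low and let $\alpha\in H^i(U,\cF'\otimes\psi)$. By Proposition \ref{prop_moving}, $H^i\Glob C(\cP_0,\cG/\cG^0)=0$. So the image of $\alpha$ in $H^i\Glob C(\cP_0,\cG)$ comes from $H^i\Glob C(\cP_0,\cG^0)$. By Lemma \ref{lem_constant}, its image in $H^i\Loc C(\cP_0,\cG)$ then comes from $H^i\Loc(\cF^0)$. By Lemma \ref{lem_resolution}, the image of $\alpha$ in
\[ H^i\Loc(\cF)=H^i\Loc(\cF^0)\oplus H^i\Loc(\cF') \]
lies in the first summand. It also lies in the second, so it is zero. The injectivity of (\ref{eqn_injective}) gives $\alpha=0$.
\end{proof}

\section{Counting Selmer elements}\label{sec_counting}

We return to $\bbF_q$. Fix $L$ of large degree $d$, and put $N=\dim U_L$. In this section, $C$ denotes a constant depending only on $\ell,k,g,h$ and the weights.

\subsection{Two estimates}

\begin{lemma}\label{lem_density}
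If $q$ is large in terms of $g,h$ and the weights, then $|U_L(\bbF_q)|\geq q^N/2$ for large $d$.
\end{lemma}
\begin{proof}
Let $x$ be a closed point of degree at most $d/4$. By Lemma \ref{lem_codim} and B\'ezout's theorem, the proportion of sections for which $\Delta(b)$ has a multiple zero at $x$ is at most $(12h)^2q^{-2\deg x}$. The sum over all such $x$ is at most $(12h)^2(2g+2)/(q-1)$.

Any other non-transverse section satisfies $0\neq\Delta(b)=f_1^2f_2$, where $f_1$ is a section of one of $O(d)$ line bundles of degree greater than $d/4$. For each of these, the equation defines a variety in at most $Cd$ variables, cut out in degree at most $12h$. By Lemma \ref{lem_codim}, its components which meet $\Delta(b)\neq0$ have dimension at most $N-d/48h+2$. Their degrees sum to at most $C^d$. So there are $O(C^dq^{N-d/48h})$ such sections.
\end{proof}

Let $U'$ be the pullback of $U$ by the Lang cover $\Pic^0\to\Pic^d$, $y\mapsto L+\Fr(y)-y$. Then $U'(\bbF_q)=\Pic^0(\bbF_q)\times U_L(\bbF_q)$. The geometric cohomology of a sheaf pulled back to $U'$ is a direct sum of the cohomology groups of twists on $U$ by characters $\psi$ as in Theorem \ref{thm_vanishing}.

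\begin{lemma}\label{lem_betti}
The compactly supported geometric Betti numbers of $\cF$ and of $\sgn$ on $U'$ have sum $O(C^d)$.
\end{lemma}
\begin{proof}
By Katz \cite[Theorem 12]{Kat01}, a closed subset of $\bbA^a$ in characteristic $p$, defined by $a'$ equations of degree at most $\delta$, has compactly supported Betti sum at most $3(\delta+2)^{a+a'}$. The proof uses only a bound for Euler characteristics and the affine weak Lefschetz theorem, so it applies to coefficients in $\bbF_2$ as well as in $\Lambda$. We will describe our spaces by $Cd+O(1)$ variables and equations, of degree at most $C$.

Choose a finite map $\phi:X\to\bbP^1$ over $\bbF_q$ of degree at most $g+1$. Write $L=L_0\otimes\phi^*\mathcal O(a)$, with $p\mid a$ and with $L_0$ in a fixed finite set. The line bundles occurring on $U'$ are $L_y\otimes\phi^*\mathcal O(a)$, where $L_y=L_0+\Fr(y)-y$. We need only boundedly many powers of $L_y$, and the bundle of $1$-jets of $L_y^{12h}$. (Taking jets commutes with twisting by $\phi^*\mathcal O(a)$, because $p\mid a$.)

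Stratify $\Pic^0$ into finitely many affine pieces, on each of which the direct images of these bundles are constant sums of line bundles on $\bbP^1$. Embed each piece as an intersection of quadrics, including among the coordinates the structure constants for multiplication and for taking jets. None of this depends on $d$. A section $b$ is now given by $Cd+O(1)$ further variables.

Let $\cJ$ be the bundle of $1$-jets in which the jet of $\Delta(b)$ lies. The section $b$ is transverse exactly when this jet vanishes nowhere. For a suitable $a'\leq Cd$, this holds exactly when the image of the induced map
\[ H^0(X,\cJ^\vee\otimes\phi^*\mathcal O(a'))\to H^0(X,\phi^*\mathcal O(a')) \]
contains the $a'$-th powers of both coordinates of $\bbP^1$, and the map is then onto. Adjoining preimages of these two powers replaces each piece of $U'$ by an affine bundle over it, which has a description of the required size. This bounds $H^*_c(U',\bbF_2)$. It also treats $\sgn$, whose reduction modulo $2$ is constant.

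For $\cF$ we must bound the Betti numbers of the total space of $V^k$ over $U'$. An element of $V_b$ is an $E[\ell]$-torsor away from $\Delta(b)=0$ on which each inertia group has a fixed point. Its normalization is given by a locally free $\mathcal O_X$-algebra $\cA$ of rank $\ell^2$, with discriminant exponent $(\ell-1)^2$ at each zero of $\Delta(b)$. Any other order, and any torsor without such a fixed point, has a larger exponent. So $V_b$ classifies the algebras $\cA$ of one particular degree, equipped with a torsor structure away from $\Delta(b)=0$. These objects have no automorphisms.

The torsor isomorphism $\cA\otimes\cA\to\cA\otimes\mathcal O(E[\ell])$ and its inverse have poles of order bounded in terms of $\ell$, as the discriminant exponents are bounded. Here we take for $\mathcal O(E[\ell])$ the sum of powers of the line bundle given by the division polynomials. The summands of $\phi_*\cA$ have degrees between $-Cd$ and $0$. By tameness the algebras $\cA$ vary in a flat family, and their splitting types divide the total space into at most $d^C$ strata.

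Once splittings are chosen, the module structures, multiplications, torsor isomorphisms and their inverses are matrices of bounded size. Their entries are polynomials of degree at most $Cd+O(1)$, and the axioms are identities of bounded degree. Thus Katz's bound applies to the bundle of splittings over each stratum. This bundle is a torsor under a connected affine group, whose reductive quotient is a product of general linear groups of bounded total rank. The Betti numbers of its classifying stack grow polynomially with the degree. By the spectral sequence of the quotient, passing to the stratum multiplies the bound by at most a power of $d$.
\end{proof}

\subsection{The main theorems}

\begin{proof}[Proof of Theorems \ref{thm_general} and \ref{thm_moments}]
By Lemma \ref{lem_basic}, the trace of Frobenius on $\cF$ at $b\in U_L(\bbF_q)$ is $|\Sel_\ell(E_b)|^k$. Frobenius commutes with each $\gamma_\fra$. So it permutes the basis $\theta_\gamma$ of $\cF^0$ through its action on $T^k$, and its trace on $\cF^0$ is $|T^{\Fr}|^k\prod_{i=1}^k(\ell^i+1)$.

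By Theorem \ref{thm_vanishing} and Poincar\'e duality, $\cF'$ has no compactly supported cohomology on $U'$ in degrees greater than $2(N+g)-cd$. The trace formula, Deligne's bound on weights and Lemma \ref{lem_betti} give
\[ \sum_{b\in U_L(\bbF_q)}\operatorname{tr}(\Fr\mid\cF'_b)=O(C^dq^{N-cd/2}). \]
This is $O(q^{N-cd/4})$ once $q\geq C^{4/c}$. Dividing by $|U_L(\bbF_q)|$ and using Lemma \ref{lem_density}, we obtain the moments. The same argument for $\sgn$, with $\ell=3$, gives the estimate for root numbers. Theorem \ref{thm_moments} follows by Proposition \ref{prop_two_points}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_distribution}]
We use the fact that moments and parity together determine the distribution, as in \cite{HB94}. Suppose that the first part fails along a sequence of curves with $q\to\infty$. Choose for each an offending line bundle of sufficiently large degree, and consider the distributions of $s=\dim\Sel_\ell(E)-2\geq0$. By Theorem \ref{thm_moments} and Lemma \ref{lem_basic}, a subsequence converges in total variation to a distribution different from $\PR_\ell$, whose generating function $G(z)$ is entire and satisfies
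\[ G(\ell^k)=\prod_{i=1}^k(\ell^i+1)\quad(k\geq0),\qquad G(-1)=0. \]
The generating function $G_0(z)=\prod_{i\geq0}(1+\ell^{-i}z)/(1+\ell^{-i})$ of $\PR_\ell$ has the same properties. So
\[ \frac{G(z)-G_0(z)}{\prod_{i\geq0}(1-\ell^{-i}z)} \]
is entire. On the circle $|z|=\ell^{k+1/2}$, the numerator is $O(\ell^{(k+1)^2/2})$ by the Cauchy--Schwarz inequality, and the denominator is $\gg\ell^{(k+1)^2/2}$. Both estimates are uniform in $k$. The quotient is therefore constant. It vanishes at $-1$, so $G=G_0$, a contradiction.

For the second part, note that $\PR_\ell(0)$ and $\PR_\ell(1)$ both tend to $1/2$ as $\ell\to\infty$. Choose two sufficiently large primes, and apply the first part, with a smaller $\delta$, to one which does not divide $q$. The result follows from the inequalities $2\leq\operatorname{rank}E(K)\leq\dim\Sel_\ell(E)$.
\end{proof}

\end{document}
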